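\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\Z{\mathbb Z}
\def\C{\mathbb C}
\newcommand{\ep}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{Theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}

\begin{document}

\title[Soliton resolution for the $x$-periodic KP-I equation]
{Soliton resolution for the KP-I equation with data periodic in the direction of propagation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finite energy solution of the KP-I equation which is periodic in $x$ and localized in $y$ splits, for large times, into Zaitsev solitary waves, explicit bound states of such waves, and a remainder tending to zero in $L^p$, $2<p<6$. The data have arbitrary size and satisfy no weighted or spectral assumption. The waves correspond to the zeros of a bounded analytic function attached to the initial datum.
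\end{abstract}
\maketitle

\section{Introduction}
This paper concerns the large time behavior of real solutions of the Kadomtsev-Petviashvili (KP-I) equation
\begin{equation}\label{kp}
u_t+u_{xxx}+6uu_x-3\p_x^{-1}u_{yy}=0,\qquad (x,y)\in\T\times\R ,
\end{equation}
where $\T=\R/2\pi\Z$ carries the measure $dx/2\pi$. Other periods and normalizations reduce to this one by scaling. The energy space is
$$
E=\Big\{u\in L^2(\T\times\R)\,:\ \int_\T u\,dx=0,\quad u_x\in L^2,\quad \p_x^{-1}u_y\in L^2\Big\}.
$$
A \emph{finite energy solution} is any distributional solution $u\in L^\infty(\R_+;E)$. It is continuous in time with values in $L^2$. Every $u_0\in E$ gives rise to one, by the classical Galerkin argument based on the conservation of mass and energy (cf.\ \cite{Tom}). We shall not need uniqueness.

Equation \eqref{kp} has the traveling waves of Zaitsev \cite{Z}. We label them by \emph{pairs} $(\zeta,r)$, where $\zeta=\alpha+i\beta$ lies in the upper half-plane $\C_+$ and $r\geq1$ is an integer. The profile is
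\begin{equation}\label{Q}
Q_{\zeta,r}=2\p_x^2\log\Big(\cosh(2r\beta y)+\frac{2\beta}{\sqrt{r^2+4\beta^2}}\cos\big(r(x-(2\alpha+r)y)\big)\Big).
\end{equation}
It moves in the $y$ direction with speed $12\alpha+6r$, which we call the speed of the pair.
\medskip

Molinet, Saut and Tzvetkov \cite{MST} proved that KP-I is globally well-posed for localized perturbations, of any size, of non localized waves such as \eqref{Q} or the KdV line soliton. Their motivation was dynamical: they expected the unstable line soliton to evolve towards a Zaitsev wave. The Cauchy theory has since reached the energy space \cite{IKT,Ro,GM}. The instability of the line soliton was proved in \cite{RT1}. Orbital stability is known for slow line solitons and for $y$-periodic Zaitsev waves near the bifurcation \cite{RT2,Ya}, and for the lump \cite{LW}.

Much less is known about what a general solution eventually does. On $\R^2$, asymptotics were obtained for small localized data \cite{HN,HIT,DLP}, and virial arguments give decay of large solutions in certain regions \cite{MMPP}. For KP-II on $\R^2$, which has no localized solitary waves, Chen \cite{Ch} proved scattering for large localized data. Soliton resolution is known for several integrable equations on the line with weighted data, see for instance \cite{BJM,GGM}. The result closest to ours in spirit is that of Badreddine, Killip and Vi\c{s}an \cite{BKV}, who identify the limits along rays of all $L^2$ solutions of the Benjamin-Ono equation.

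On $\T\times\R$ we know of no description of the large time dynamics of \eqref{kp}, even for small data. The inverse scattering theory of \cite{KPFS} in this geometry concerns KP-II. The problem is not perturbative. Linear waves decay only like $t^{-1/2}$, the quadratic nonlinearity has three-wave resonances, and there are arbitrarily small solitary waves. Moreover the radiation travels at all speeds, so that no region of space is free of it.
\medskip

Our purpose is to prove soliton resolution for \eqref{kp} in the whole energy space. Since waves with equal speeds need not separate, we first describe their bound states. Take a nonempty, finite or countable family of distinct pairs $(\zeta_j,r_j)$, all of the same speed $c$, with $\sum\im\zeta_j<\infty$. Given $\gamma_j\in\C\setminus\{0\}$, set
$$
f_j=e^{i(\zeta_jx-\zeta_j^2y)}+\gamma_je^{i((\zeta_j+r_j)x-(\zeta_j+r_j)^2y)}
$$
and
\begin{equation}\label{bs}
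\tau_N=\det\Big(\int_x^\infty f_j\overline{f_{j'}}\,dx'\Big)_{j,j'\leq N},\qquad V=\lim_{N}\,2\p_x^2\log\tau_N .
\end{equation}
The limit is in the sense of distributions, and is not needed for a finite family. We call $V$ a \emph{bound state} of speed $c$. For a single pair, $V$ is a translate of \eqref{Q}. For finitely many pairs it is the initial value of one of the Gram determinant solutions of \cite{PS,LGZZ}, which in the frame $y=ct$ is quasi-periodic in time.

In Section~2 we associate to each $u_0\in E$ a holomorphic function $D$ on $\C_+$, bounded by $1$, which is conserved by the flow. Its zeros, counted with multiplicity, satisfy
\begin{equation}\label{trace}
\sum_{D(\zeta)=0}\im\zeta\leq\frac18\|u_0\|_{L^2}^2 .
\end{equation}

\begin{Theorem}\label{thm1}
Let $u_0\in E$. There is an at most countable list $\Sigma$ of pairs $(\zeta,r)$, repetitions allowed, which depends only on $u_0$ and has the following properties.

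The strings $\zeta,\zeta+1,\dots,\zeta+r-1$ form a partition of the zeros of $D$, counted with multiplicity.

Let $u$ be a finite energy solution with $u(0)=u_0$, and let $t_n\to+\infty$ be any sequence. After extraction of a subsequence, there are nonzero bound states $V_j\in E$ of speeds $c_j$, whose pairs together make up $\Sigma$, and real numbers $y_n^j$ with
$$
y_n^j/t_n\to c_j,\qquad |y_n^j-y_n^{j'}|\to\infty\quad (j\neq j'),
$$
such that, for $2<p<6$,
\begin{equation}\label{res}
\lim_{N\to\infty}\limsup_{n\to\infty}\Big\|u(t_n,x,y)-\sum_{j\leq N}V_j(x,y-y_n^j)\Big\|_{L^p(\T\times\R)}=0 .
\end{equation}
\end{Theorem}

In particular, $u(t)\to0$ in $L^p$ \emph{if and only if} $D$ has no zero. When the speeds are distinct, neither bound states nor subsequences are needed.

\begin{Theorem}\label{thm2}
Suppose that the pairs $(\zeta_j,r_j)$ of $\Sigma$ have pairwise distinct speeds $c_j$. Then there are functions $x_j(t)$ and $y_j(t)=c_jt+o(t)$ such that, for $2<p<6$,
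$$
\lim_{N\to\infty}\limsup_{t\to+\infty}\Big\|u(t,x,y)-\sum_{j\leq N}Q_{\zeta_j,r_j}\big(x-x_j(t),y-y_j(t)\big)\Big\|_{L^p(\T\times\R)}=0 .
$$
\end{Theorem}

The hypothesis holds if the zeros of $D$ are simple, have distinct real parts, and no two differ by $1$. In that case all $r_j$ equal $1$. The symmetry $(t,x)\mapsto(-t,-x)$ gives analogous statements as $t\to-\infty$. We obtain no rate of decay for the remainder. Nor do we treat the cylinder $\R\times\T$, on which the line soliton lives.
\medskip

The proof identifies every weak limit of $u(t_n,x,y_n+y)$, without solving an inverse problem for $u$. We use the Jost functions of Manakov, Fokas-Ablowitz and Zhou \cite{Ma,FA,Zh}. For periodic $u$ they solve an infinite system of the type studied by Beals and Coifman \cite{BC}. Their exterior products obey bounds which hold up to the real axis and require no decay of $u$. For large times, we order the Jost functions by the size of their exponential factors and eliminate them one after the other. The resulting inequalities add up to the case of equality in Hadamard's inequality, which forces the limit to be reflectionless. Where two exponential factors have the same size, a Wronskian in the spectral parameter takes over. It excludes multiple poles, and also singular inner factors, which for the cubic Schr\"odinger equation are carried by the solutions of infinite order of \cite{BLM}.

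Several ideas come from elsewhere. That limits of translates should be reflectionless is the content of Remling's theorem for Jacobi matrices \cite{Re}. The treatment of square integrable potentials by truncation and a sum rule goes back to Deift and Killip \cite{DK}. The elimination is a soft version of the triangular factorizations of Deift and Zhou \cite{DZ}, and the Wronskian is used as in Nevanlinna's second main theorem.
\medskip

Section~2 constructs the Jost functions and $D$, and Section~3 gives their time evolution. Section~4, the core of the paper, studies their large time limits. In Section~5 we deduce formula \eqref{bs}, and Section~6 completes the proof of Theorem~\ref{thm1}. The last section contains the proof of Theorem~\ref{thm2} and an application to perturbations of $Q_{\zeta,1}$.

\section{Jost functions for data of finite energy}
From now on $k=\alpha+i\beta$ denotes a point of $\C_+$. We write $\av f$ for the mean over $\T$, $(f,g)=\av{fg}$ for the bilinear pairing, and $\|f\|$ for the norm of $L^2(\T)$. The same symbols are used on exterior powers, so that $\|f_1\wedge\dots\wedge f_N\|^2$ is a Gram determinant. The space $L^pH^s$ is $L^p(\R_y;H^s(\T_x))$.

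Let $u\in E$ and $w=\p_x^{-1}u_y$. From $\p_y\|u\|^2=-2\av{u_xw}$ and $\|u\|_{L^\infty_x}^2\lesssim\|u\|\,\|u_x\|$ we get
\begin{equation}\label{sob}
\|u\|_{L^\infty L^2}+\|u\|_{L^2L^\infty}+\|u\|_{L^6}\lesssim\|u\|_E .
\end{equation}
Also $E\subset H^{1/2}(\T\times\R)$, by the Cauchy-Schwarz inequality on the Fourier side.

The function $\psi=e^{i(kx-k^2y)}\mu$, with $\mu$ periodic in $x$, solves $i\psi_y+\psi_{xx}+u\psi=0$ if and only if
\begin{equation}\label{jost}
i\mu_y+\mu_{xx}+2ik\mu_x+u\mu=0 .
\end{equation}
Let $G_kg$ be the bounded solution, of mean zero, of $ih_y+h_{xx}+2ikh_x=\av g-g$. On the Fourier mode $l\neq0$, the operator $G_k$ is a convolution in $y$ with a kernel bounded by $e^{-2\beta|l||y|}$. Therefore
\begin{gather}
\|G_kg(y)\|\leq\int e^{-2\beta|y-y'|}\|g(y')\|\,dy',\label{G1}\\
\beta\|G_kg\|_{L^2H^{s+1}}+\beta^{1/2}\|G_kg\|_{L^\infty H^{s+1/2}}\lesssim\|g\|_{L^2H^s}.\label{G2}
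\end{gather}
Since $\av u=0$, a bounded solution of \eqref{jost} tends to $1$ as $y\to+\infty$ exactly when
\begin{equation}\label{int}
\mu=1+G_k(u\mu)-i\int_y^\infty\av{u\,G_k(u\mu)}\,dy' .
\end{equation}
For $\beta\geq\beta_0=C(1+\|u\|_E^2)$ the right hand side is a contraction of $C_b(\R;L^2(\T))$. The solution is holomorphic in $k$, depends continuously on $u\in L^2L^\infty$, and satisfies
\begin{equation}\label{large}
\|\mu-1\|\lesssim\beta^{-1/2},\qquad|\av\mu-1|\lesssim\beta^{-1}.
\end{equation}
As $y\to-\infty$, it tends to a constant $a(k)$. In the same way we construct the solution $\mu^*$ of $-i\mu^*_y+\mu^*_{xx}-2ik\mu^*_x+u\mu^*=0$ which tends to $1$ as $y\to+\infty$. For $l\in\Z$ and finite $I\subset\Z$ we put
$$
\mu_l(k)=e^{ilx}\mu(k+l),\quad\mu_l^*(k)=e^{-ilx}\mu^*(k+l),\quad\omega_I=\bigwedge_{l\in I}\mu_l,\quad\omega_I^*=\bigwedge_{l\in I}\mu^*_l .
$$

\begin{prop}\label{direct}
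There is a unique holomorphic function $D$ on $\C_+$ such that
\begin{equation}\label{D}
|D|\leq1,\qquad|1-D(k)|\leq\frac{\|u\|_{L^2}^2}{4\beta},
\end{equation}
and $D(k)=a(k)D(k-1)$ for $\beta\geq\beta_0$. The functions $\mu,\mu^*$ extend meromorphically to $\C_+$. For every $y$ and every interval of integers $J=[l_-,l_+]$,
\begin{equation}\label{wedge}
(\mu_l,\mu^*_{l'})=\delta_{ll'},\qquad\|\omega_J\|\leq\frac1{|D(k+l_--1)|},\qquad\|\omega^*_J\|\leq\frac1{|D(k+l_+)|}.
\end{equation}
The function $F=D(k-1)\mu$ tends to $D(k-1)$ as $y\to+\infty$ and to $D(k)$ as $y\to-\infty$. It satisfies $F-\av F=G_k(uF)$. The norms $\|F\|_{L^\infty H^1}$ and $\|F_{xx}\|_{L^2}$, and the same norms of $D\mu^*$, are bounded in terms of $\|u\|_E$ and $1/\beta$.
\end{prop}

\begin{proof}
Let $\mathcal W$ be a finite interval of integers, let $\Pi$ be the projection on the span of $e_l=e^{ilx}$, $l\in\mathcal W$, and let $M>0$. We replace multiplication by $u$ with the Hermitian matrix $U(y)=1_{|y|\leq M}\Pi u\Pi$, whose diagonal is zero. The above construction applies with the same $\beta_0$ and gives $\mu_l,\mu^*_l,a_l$ for $l\in\mathcal W$. For $\beta\geq\beta_0$, they converge to $\mu_l,\mu_l^*,a(k+l)$ as $\mathcal W$ exhausts $\Z$ and $M\to\infty$.

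Consider the truncated problem. The vectors $e^{-i(k+l)^2y}\mu_l$ solve
$$
i\theta_y=\big((k-i\p_x)^2-U\big)\theta ,
$$
and the vectors $e^{i(k+l)^2y}\mu^*_l$ solve the transposed system. Their pairings do not depend on $y$. Letting $y\to\pm\infty$ gives $(\mu_l,\mu^*_{l'})=\delta_{ll'}$. Since $\mu_l$ is bounded,
$$
\mu_l\in e_l+{\rm span}\{e_{l'}:l'<l\}\ \ (y>M),\qquad\mu_l\in a_le_l+{\rm span}\{e_{l'}:l'>l\}\ \ (y<-M).
$$
Thus the $\mu_l$ are obtained from the Gauss factorization of a transfer matrix which is entire in $k$, and they are meromorphic. By Liouville's formula $\omega_{\mathcal W}=\bigwedge_{\mathcal W}e_l$, and so $\prod a_l=1$. We set $D_j=\prod_{l\leq j}a_l$.

Let $S=\{l\in\mathcal W:l\leq j\}$ and $R=\omega_S$. Write $e_{S'}=\bigwedge_{S'}e_l$. Then $R=e_S$ for $y>M$, and
$$
iR_y=(H+2k\mathsf N-\widehat U)R,\qquad\mathsf Ne_{S'}=\Big(\sum_{l\in S'}l-\sum_{l\in S}l\Big)e_{S'}.
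$$
Here $H$ is a real diagonal matrix with $He_S=0$, and $\widehat U$ is the Hermitian derivation induced by $U$. The point is that $\mathsf N\geq0$. Consequently $R$ is entire in $k$ and
$$
\p_y\|R\|^2=4\beta\|\mathsf N^{1/2}R\|^2\geq0,\qquad\|R\|\leq1 .
$$
The coefficient $d(y)$ of $e_S$ in $R$ equals $1$ for $y>M$ and $D_j$ for $y<-M$. Hence $|D_j|\leq1$ and $4\beta\int_{-M}^M\|\mathsf N^{1/2}R\|^2dy\leq1-|D_j|^2$.

The matrix $\widehat U$ couples $e_S$ only to the $e_{S'}$ obtained by replacing one $l\leq j$ by one $l'>j$. The corresponding entry has modulus $|u_{l'-l}|$, where $u_l$ are the Fourier coefficients of $u$, and $\mathsf N=l'-l$ on this vector. It follows that
$$
|d'|^2\leq\sum_{l\leq j<l'}\frac{|u_{l'-l}|^2}{l'-l}\ \|\mathsf N^{1/2}R\|^2\leq\frac12\|u(y)\|^2\,\|\mathsf N^{1/2}R\|^2 .
$$
Therefore $|1-D_j|^2\leq\|u\|_{L^2}^2(1-|D_j|^2)/8\beta$. As $1-|D_j|^2\leq2|1-D_j|$, the function $D_j$ satisfies \eqref{D}.

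Similarly, $D_j\,\omega_{\mathcal W\setminus S}$ equals $e_{\mathcal W\setminus S}$ for $y<-M$, and its norm decreases in $y$. We have thus shown
$$
\|\omega_{\{l\leq j\}}\|\leq1,\qquad\|\omega_{\{l>j\}}\|\leq|D_j|^{-1}.
$$
The Hadamard-Fischer inequality $\|\omega_{I\cap I'}\|\,\|\omega_{I\cup I'}\|\leq\|\omega_I\|\,\|\omega_{I'}\|$ and Jacobi's identity $\|\omega_J^*\|=\|\omega_{\mathcal W\setminus J}\|$ now give
\begin{equation}\label{wt}
\|\omega_J\|\leq|D_{l_--1}|^{-1},\qquad\|\omega_J^*\|\leq|D_{l_+}|^{-1}.
\end{equation}

It remains to remove the truncation. Let $\mathcal F$ be the set of locally uniform limit points of $D_0$ as $\mathcal W$ exhausts $\Z$ and $M\to\infty$. It is compact and nonempty, and its elements satisfy \eqref{D}. Notice that $D_j(k)$ is the function $D_0(k+j)$ for the window $\mathcal W-j$. By Vitali's theorem, $\mathcal F$ is therefore stable under the map $\Delta(k)\mapsto a(k)\Delta(k-1)$.

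If $\Delta$ satisfies \eqref{D}, then $i(1-\Delta)$ is the Cauchy transform of a finite positive measure. So $\Delta\to1$ along horizontal lines, and the same then holds for $a$. It follows that any limit point $D\in\mathcal F$ of the iterates of our map is a fixed point. A fixed point satisfying \eqref{D} must equal $\prod_{j\geq0}a(k-j)$, whence uniqueness.

Along a sequence of truncations for which $D_0\to D$, we have $D_j\to D(\cdot+j)$ for all $j$. By \eqref{wt} and Vitali's theorem, $D_{l-1}\mu_l$ and $D_l\mu_l^*$ converge in $C_b(\R;L^2)$, locally uniformly on $\C_+$. This proves \eqref{wedge}. The limits of $F$ and the identity $F-\av F=G_k(uF)$ extend from large $\beta$ by analyticity. The regularity follows from $\|F\|\leq1$ and \eqref{G2} with $s=0,\frac12,1$.
\end{proof}

Set $b_\zeta(k)=(k-\zeta)/(k-\bar\zeta)$. Then $|D|\leq\prod|b_\zeta|$, the product being taken over the zeros of $D$. Letting $k\to i\infty$ in \eqref{D} yields \eqref{trace}.

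\section{Time evolution of the Jost functions}
Let $u$ be a finite energy solution. We indicate the dependence on $(t,y)$ by writing $\mu(t,y)$, and we set $\phi(t,y;k)=4k^3t-k^2y$.

\begin{prop}\label{evol}
The function $D$ does not depend on $t$. For $t>0$ and $y\in\R$ there is a constant $C=C(t,y)$ such that, for every finite family of scalars $c_l$ and every $k$ which is not a pole of the functions involved,
\begin{equation}\label{prop}
\Big\|\sum c_l\,e^{i\phi(t,y;k+l)}\mu_l(t,y)\Big\|\leq e^{C\beta(1+\beta^2)}\Big\|\sum c_l\,\mu_l(0,0)\Big\| .
\end{equation}
\end{prop}

\begin{proof}
Let $\mathcal L$ be the operator in \eqref{jost} and let
$$
\mathcal M=\p_t+4ik^3+4(\p_x+ik)^3+6u(\p_x+ik)+3u_x-3iw .
$$
For smooth $u$ one has the Lax identity $[\mathcal L,\mathcal M]=-(u_t+u_{xxx}+6uu_x-3w_y)$.

Let $u^\ep$ be the mollification of $u$ in $(x,y)$. It is $C^1$ in time with values in every Sobolev space. It solves \eqref{kp} with the right hand side $\rho^\ep=6u^\ep u^\ep_x-6(uu_x)^\ep$. Since $\|uu_x\|_{L^1L^2}\leq\|u\|_{L^2L^\infty}\|u_x\|_{L^2}$, we have $\rho^\ep(t)\to0$ in $L^1L^2$ for every $t$, with a uniform bound.

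Fix $k$ with $\beta$ large, and let $\mu^\ep,a^\ep,\mathcal L^\ep,\mathcal M^\ep$ correspond to $u^\ep$. By \eqref{int} and \eqref{G2}, $\mu^\ep$ is $C^1$ in time with values in every $C_b(\R;H^s)$. The function $h=\mathcal M^\ep\mu^\ep$ is bounded. It tends to $0$ as $y\to+\infty$ and to $\p_ta^\ep$ as $y\to-\infty$. Moreover $\mathcal L^\ep h=-g$ with $g=\rho^\ep\mu^\ep$, so that
$$
h=G_k(u^\ep h+g)-i\int_y^\infty\av{u^\ep G_k(u^\ep h+g)+g}\,dy'.
$$
By \eqref{G1}, $G_k$ maps $L^1L^2$ to $L^\infty L^2\cap L^2L^2$. Hence $\|h\|_{L^\infty L^2}\lesssim\|g\|_{L^1L^2}\to0$.

In the limit, $a$ is independent of $t$, and so is $D$. We also obtain $\mathcal M\mu=0$ in the sense of distributions. By analyticity, $\mathcal MF=0$ for all $k\in\C_+$. Since $u$ is continuous in time with values in $L^2L^\infty$, Vitali's theorem shows that $F$ is continuous in $(t,y)$ with values in $L^2(\T)$.

Let $\theta$ be the sum on the left of \eqref{prop}, and put $P=\alpha-i\p_x$. Then
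\begin{align*}
\theta_y&=-i(P+i\beta)^2\theta+iu\theta,\\
\theta_t&=4i(P+i\beta)^3\theta-3i(uP+Pu)\theta+6\beta u\theta+3iw\theta .
\end{align*}
Locally in $(t,y)$ we have $\theta\in L^\infty H^1\cap L^2H^2$ and $\theta_t\in L^2H^{-1}$. This justifies the identity
$$
(\p_t+c\p_y)\|\theta\|^2=\beta\Big(-24\|P\theta\|^2+4c\,(P\theta,\bar\theta)+12\av{u|\theta|^2}+8\beta^2\|\theta\|^2\Big).
$$
By \eqref{sob}, $|\av{u|\theta|^2}|\lesssim\|\theta\|(\|\theta\|+\|P\theta\|)$. So the right hand side is at most $C\beta(1+c^2+\beta^2)\|\theta\|^2$. Since $\|\theta\|^2$ is continuous, we may integrate this inequality along the segment from $(0,0)$ to $(t,y)$, with $c=y/t$. This gives \eqref{prop}.
\end{proof}

\section{The Jost functions in the large time limit}
\subsection{Functions of bounded type}
We recall some classical facts, for which we refer to \cite{dB,RR}. Let $\mathcal N$ be the class of quotients $f=g/q$, where $g$ is a bounded holomorphic function on $\C_+$ with values in a Hilbert space, and $q\not\equiv0$ is bounded, holomorphic and scalar. If $f\not\equiv0$, the measures $\log\|f(\alpha+i\beta)\|\,d\alpha$ converge vaguely as $\beta\to0$ to a signed measure $\sigma(f)$. It is the boundary measure in the Riesz representation of $\log\|f\|$, and it is additive under multiplication by scalar functions. Denote by $\mathcal P$ the Poisson integral.

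(a) If $f\in\mathcal N$ has no pole and is bounded along $k=i\beta$, $\beta\to\infty$, then $\log\|f\|\leq\mathcal P[\sigma(f)]$. In particular $\sigma(f)\leq0$ implies $\|f\|\leq1$.

(b) In the lattice of measures, $\sigma(f)=\sup_{\|\xi\|=1}\sigma((f,\xi))$. Indeed, we may assume $\|f\|\leq1$. If $\sigma_*$ is the supremum, then (a) applied to each $(f,\xi)$ gives $\log\|f\|\leq\mathcal P[\sigma_*]$.

By \eqref{D} and the Riesz representation, $\sigma(D)$ is a finite negative measure.

For $\zeta\in\C_+$, let $\nu_\zeta(f)$ be the order of $f$ at $\zeta$, and put $\epsilon_\zeta=1$. For real $\zeta$, put $\epsilon_\zeta=0$ and
$$
\nu_\zeta(f)=-\frac1\pi\sigma(f)(\{\zeta\})=-\limsup_{\beta\to0}\beta\log\|f(\zeta+i\beta)\| .
$$
A \emph{disc at} $\zeta$ is a small disc in $\C_+$, centered at $\zeta$ in the first case and tangent to $\R$ at $\zeta$ in the second. A sequence $f_n$ is \emph{tame at} $\zeta$ if $qf_n$ is uniformly bounded on some disc at $\zeta$, for a fixed bounded holomorphic $q\not\equiv0$. The next two properties hold for scalar functions of bounded type on such discs.

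(c) $\nu_\zeta(fg)=\nu_\zeta(f)+\nu_\zeta(g)$, $\ \nu_\zeta(f+g)\geq\min(\nu_\zeta(f),\nu_\zeta(g))$, and $\nu_\zeta(f')\geq\nu_\zeta(f)-\epsilon_\zeta$.

(d) Sums, products and derivatives of tame sequences are tame. If a tame sequence converges to $f$ and $\nu_\zeta(f_n)\geq\lambda$ for all $n$, then $\nu_\zeta(f)\geq\lambda$.

For $\zeta\in\C_+$ this is elementary. For real $\zeta$, use the variable $z=1/(\zeta-k)$. The disc becomes a half-plane $\im z>Y$, and $-\nu_\zeta$ is the mean type, which is additive. A bounded function satisfies $|f|\leq e^{-\nu_\zeta(f)(\im z-Y)}\sup|f|$ there. Cauchy's formula gives a similar bound for $\p_zf$ on a smaller half-plane, and $\p_k=z^2\p_z$ with $\nu_\zeta(z)=0$. Both (c) and (d) follow.

\begin{lemma}\label{usc}
Let $f\not\equiv0$ be holomorphic on $\C_+$ with $\|f\|\leq1$. Let $f_n$ be holomorphic and uniformly bounded on a rectangle $S=(\alpha_1,\alpha_2)\times(0,h)$, with $\|f_n\|\leq e^{C_n\beta}\|f\|$ on $S$. Assume that $f_n\to f_\infty$ and that the vague limit $\sigma(f_\infty)$ exists. Then $\sigma(f_\infty)\leq\sigma(f)$ on $(\alpha_1,\alpha_2)$.
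\end{lemma}

\begin{proof}
Let $K$ be a compact subinterval of the base of $S$, and let $H=\mathcal P[1_K\sigma(f)]$. By (a), $\log\|f\|\leq H$. So the subharmonic function $\log\|f_n\|-H$ is at most $C_n\beta$. Near the three other sides of $S$ it is at most a constant $C$ independent of $n$. It is therefore bounded by $C$ times the harmonic measure of these three sides. Let $n\to\infty$, and then $\beta\to0$.
\end{proof}

\subsection{The limit functions}
Let $t_n\to+\infty$ and $y_n$ be such that
$$
y_n/t_n\to c\in[-\infty,+\infty],\qquad u(t_n,x,y_n+y)\rightharpoonup V\ \text{ in }E .
$$
Set $\mu^n(y)=\mu(t_n,y_n+y)$, and define $\mu^{*n}$ in the same way. Recall that $D$ does not depend on time. By Proposition~\ref{direct} and Ascoli's theorem, we may assume that $D(k-1)\mu^n$ and $D\mu^{*n}$ converge in $L^2(\T)$, locally uniformly in $(y,k)$. The limits $\mu^\infty,\mu^{*\infty}$ satisfy \eqref{large} and \eqref{wedge}, and $\mu^\infty$ solves \eqref{jost} with the potential $V$. We define
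$$
\sigma_l=\sup_y\sigma(\mu_l^\infty(y)),\qquad\nu_{\zeta,l}=\inf_y\nu_\zeta(\mu^\infty_l(y)).
$$
By \eqref{wedge}, $|D(k)|\leq\|\mu^\infty\|\leq|D(k-1)|^{-1}$. Hence $\sigma_0$ is a finite measure, and
$$
\delta(k)=\exp\Big(\frac1{\pi i}\int\frac{d\sigma_0(s)}{s-k}\Big)\prod_{\zeta\in\C_+}b_\zeta(k)^{\nu_{\zeta,0}}
$$
belongs to $\mathcal N$. Its zeros and poles are zeros of $D(k)D(k-1)$, and $\delta(i\beta)=1+O(1/\beta)$. We normalize the limit functions by
$$
m=\mu^\infty/\delta,\qquad m^*=\delta\mu^{*\infty},\qquad\psi(k)=e^{i(kx-k^2y)}m(k),
$$
and we define $m_l,m_l^*$ from $m,m^*$ as before. By (a), $\|m\|\leq1$. By the choice of $\delta$, there is no $\zeta\in\C_+$ for which $\psi(\zeta)$ vanishes for all $(x,y)$.

\begin{prop}\label{key}
There is an at most countable family of distinct pairs $(\zeta_j,r_j)$ of speed $c$, and there are numbers $\gamma_j\neq0$, with the following properties. The family is empty if $c$ is infinite.

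{\rm(i)} The points $\zeta_j$, $\zeta_j+r_j$ are distinct zeros of $D(k)D(k-1)$. If $Z$ is their set and $B=\prod_{\zeta\in Z}b_\zeta$, then $\|Bm^*\|\leq1$ for all $y$ and $k$.

{\rm(ii)} One has $\psi(\zeta_j)+\gamma_j\psi(\zeta_j+r_j)=0$. For each fixed $y$ and $\zeta\in\C_+$, these relations generate all the linear relations between the functions $\psi(\cdot,y;\zeta+l)$, $l\in\Z$.

{\rm(iii)} If $\zeta\in\C_+$ and $c/6-2\re\zeta\in\R\setminus\Z$, then $\nu_\zeta(\delta)$ depends only on $u(0)$, on $\zeta$, and on the integer part of $c/6-2\re\zeta$.
\end{prop}

\begin{proof}
Fix $J=[-N,N]\cap\Z$. Let $\chi_l=\mu_l(0,0)$ and $\Omega_I=\bigwedge_{l\in I}\chi_l$. These are fixed elements of $\mathcal N$, and $\Omega_I\not\equiv0$ by \eqref{wedge}. Put
$$
\theta^n_l(y)=e^{-i(k+l)^2y}\mu^n_l(y),\qquad\Phi_n^{jl}=\phi(t_n,y_n;k+j)-\phi(t_n,y_n;k+l).
$$
Then
\begin{equation}\label{phase}
\im\Phi_n^{jl}=\beta(j-l)\big(12t_n(2\alpha+j+l)-2y_n\big).
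\end{equation}
Given $\alpha_0\in\R$, we write $j\prec l$ if $|\alpha_0+j-c/12|>|\alpha_0+l-c/12|$. For $c=+\infty$ this means $j<l$, and for $c=-\infty$ it means $j>l$. The set $J$ splits into totally ordered blocks. Each block is a single index, or a couple $\{l,l'\}$ with $2\alpha_0+l+l'=c/6$. Couples occur only for $\alpha_0$ in a discrete set.

Let $S$ be a rectangle of arbitrary height whose base is a small interval around $\alpha_0$. By \eqref{phase}, if $j\prec l$ then on $S$
\begin{equation}\label{small}
|e^{i\Phi_n^{jl}}|\leq1\ \text{ for large }n,\qquad e^{i\Phi_n^{jl}}\to0 .
\end{equation}
In Steps 1 and 2, $\zeta$ is a point of $\C_+\cup\R$ with $\re\zeta=\alpha_0$, and $\nu=\nu_\zeta$.
\smallskip

\emph{Step 1. Single indices.}
Let $I\subset J$ and $l\in J\setminus I$. Let $\xi$ be a unit vector of $\bigwedge^{|I|}L^2(\T)$ with $g=(\Omega_I,\xi)\not\equiv0$. Contracting $\Omega_{I\cup\{l\}}$ with $\xi$ and dividing by $\pm g$, we obtain a vector
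\begin{equation}\label{cramer}
\chi=\chi_l+\sum_{j\in I}c_j\chi_j,\qquad c_j\in\mathcal N,\qquad\|\chi\|\leq\|\Omega_{I\cup\{l\}}\|/|g| .
\end{equation}
To such a combination we associate
\begin{equation}\label{eta}
\eta^n=\theta_l^n+\sum_{j\in I}c_je^{i\Phi_n^{jl}}\theta^n_j .
\end{equation}
By \eqref{prop}, for each $y$ we have $\|\eta^n(y)\|\leq e^{C_n\beta}\|\chi\|$ on $S$.

Suppose now that $j\prec l$ for all $j\in I$. By \eqref{small}, $\eta^n\to\theta^\infty_l$. Moreover there is a bounded scalar $q$, independent of $n$, such that $\|q\chi\|\leq1$ and $q\eta^n(y)$ is uniformly bounded on $S$. Lemma~\ref{usc} gives $\sigma(\mu_l^\infty(y))\leq\sigma(\Omega_{I\cup\{l\}})-\sigma(g)$ on the base of $S$. Property (d) gives the corresponding inequality for $\nu$. We optimize in $\xi$, using (b), and then in $y$. The result is
\begin{align}
\sigma_l&\leq\sigma(\Omega_{I\cup\{l\}})-\sigma(\Omega_I)\quad\text{near }\alpha_0,\label{s1}\\
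\nu_{\zeta,l}&\geq\nu(\Omega_{I\cup\{l\}})-\nu(\Omega_I).\label{n1}
\end{align}

\emph{Step 2. Couples.}
Let $\{l,l'\}$ be a block, let $I=\{j\in J:j\prec l\}$, and put $\lambda=\nu(\Omega_{I\cup\{l,l'\}})-\nu(\Omega_I)$. We claim that
\begin{equation}\label{n2}
\nu_{\zeta,l}+\nu_{\zeta,l'}\geq\lambda-\epsilon_\zeta .
\end{equation}
We also claim that if $\zeta\in\C_+$ and $\nu_{\zeta,l}+\nu_{\zeta,l'}<\lambda$, then $\psi(\zeta+l)$ and $\psi(\zeta+l')$ are proportional as functions of $(x,y)$.

Apply \eqref{cramer} to $(I,l)$ and to $(I\cup\{l\},l')$. We get vectors which can be written as $\chi$ and $\tilde\chi+\gamma\chi$, where $\gamma\in\mathcal N$ and
$$
\chi=\chi_l+\sum_{j\in I}c_j\chi_j,\qquad\tilde\chi=\chi_{l'}+\sum_{j\in I}\tilde c_j\chi_j .
$$
Put $\lambda_1=\nu(\chi)$ and $\lambda_2=\nu(\tilde\chi+\gamma\chi)$. By (b), the two vectors $\xi$ can be chosen so that $\lambda_1+\lambda_2\geq\lambda-\ep$, with $\ep>0$ arbitrary.

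Let $\eta^n$ and $\tilde\eta^n$ be associated to $\chi$ and $\tilde\chi$ by \eqref{eta}, with $l'$ in place of $l$ for the latter. Let $\Lambda$ be a functional of the form $\Lambda\theta=\sum_s(\theta(y_s),v_s)$, a finite sum with $v_s\in L^2(\T)$. The sequences $A_n=\Lambda\eta^n$ and $\tilde A_n=\Lambda\tilde\eta^n$ are tame at $\zeta$. They converge to $A=\Lambda\theta_l^\infty$ and $\tilde A=\Lambda\theta_{l'}^\infty$. With $\Phi_n=\Phi_n^{ll'}$ and $Y_n=\gamma e^{i\Phi_n}A_n$, estimate \eqref{prop} gives
\begin{equation}\label{two}
\nu(A_n)\geq\lambda_1,\qquad\nu(\tilde A_n+Y_n)\geq\lambda_2 .
\end{equation}
Let us show that
\begin{equation}\label{AA}
\nu(A)+\nu(\tilde A)\geq\lambda_1+\lambda_2-\epsilon_\zeta .
\end{equation}
If $\gamma\equiv0$, this follows from (d). Otherwise consider the Wronskian in $k$,
$$
Y_n\tilde A_n'-Y_n'\tilde A_n=Y_n(\tilde A_n+Y_n)'-Y_n'(\tilde A_n+Y_n).
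$$
By (c) and \eqref{two}, its order is at least $\nu(\gamma)+\lambda_1+\lambda_2-\epsilon_\zeta$. Dividing by $t_n\gamma e^{i\Phi_n}$, we find that
$$
X_n=\frac1{t_n}\Big(A_n\tilde A_n'-A_n'\tilde A_n-\frac{\gamma'}{\gamma}A_n\tilde A_n\Big)-i\frac{\Phi_n'}{t_n}A_n\tilde A_n
$$
satisfies $\nu(X_n)\geq\lambda_1+\lambda_2-\epsilon_\zeta$. The unbounded factor $e^{i\Phi_n}$ has disappeared, and $X_n$ is tame. Since $2\alpha_0+l+l'=c/6$,
$$
\Phi_n'/t_n\to24(l-l')(k-\alpha_0),\qquad X_n\to-24i(l-l')(k-\alpha_0)A\tilde A .
$$
Whether $\zeta$ is real or not, $\nu(k-\alpha_0)=0$. So (d) yields \eqref{AA}.

Choose $\Lambda_1$ with $\nu(\Lambda_1\theta_l^\infty)\leq\nu_{\zeta,l}+\ep$, and $\Lambda_2$ with $\nu(\Lambda_2\theta_{l'}^\infty)\leq\nu_{\zeta,l'}+\ep$. By (c), the functional $\Lambda_1+s\Lambda_2$ satisfies both inequalities for all but at most two $s\in\C$. Then \eqref{AA} gives \eqref{n2} as $\ep\to0$.

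For the second claim, let $\Lambda_1,\Lambda_2$ be arbitrary. The determinant $\Lambda_1\eta^n\,\Lambda_2\tilde\eta^n-\Lambda_2\eta^n\,\Lambda_1\tilde\eta^n$ does not change if we add $\gamma e^{i\Phi_n}\eta^n$ to $\tilde\eta^n$. By \eqref{two} its order is at least $\lambda$, and so is that of its limit. Divide the limit by $\delta(k+l)\delta(k+l')$, whose order is less than $\lambda$. The quotient vanishes at $\zeta$ for all $\Lambda_1,\Lambda_2$, which is the asserted proportionality.
\smallskip

\emph{Step 3. The real axis.}
We add the inequalities for the successive blocks of $J$, taking for $I$ the union of the preceding blocks. The sums telescope. Off the discrete set of exceptional $\alpha_0$ we use \eqref{s1}. For the atoms at the exceptional points we use \eqref{n1} and \eqref{n2}, where now $\epsilon_\zeta=0$. Together with \eqref{wedge}, this gives on all of $\R$
$$
\sum_{l\in J}\sigma_l\leq\sigma(\Omega_J)\leq-\sigma(D(\cdot-N-1)).
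$$
By biorthogonality, $\pm\mu_0^{*\infty}$ is the contraction of $\omega_J^{*\infty}$ with $\omega^\infty_{J\setminus\{0\}}$. Hadamard's inequality gives
\begin{equation}\label{contr}
\|\mu^{*\infty}\|\leq\|\omega_J^{*\infty}\|\,\|\omega^\infty_{J\setminus\{0\}}\|\leq\frac1{|D(k+N)|}\prod_{l\in J\setminus\{0\}}\|\mu_l^\infty\| .
\end{equation}
Therefore, for every $y$,
$$
\sigma(m^*(y))=\sigma(\mu^{*\infty}(y))+\sigma_0\leq-\sigma(D(\cdot+N))-\sigma(D(\cdot-N-1)).
$$
Since $\sigma(D)$ is finite, the right hand side tends to $0$ on bounded intervals as $N\to\infty$. Hence
\begin{equation}\label{star}
\sigma(m^*(y))\leq0 .
\end{equation}

\emph{Step 4. Interior points.}
Let $\zeta\in\C_+$. By \eqref{trace}, $D(\zeta+N)D(\zeta-N-1)\neq0$ for large $N$. Then $\Omega_J$ and $\omega_J^{*\infty}$ have no pole at $\zeta$. Call a couple $\{l,l'\}$ with $2\re\zeta+l+l'=c/6$ \emph{degenerate} if $\psi(\zeta+l)$ and $\psi(\zeta+l')$ are proportional. Let $d$ be the number of degenerate couples in $J$. Summing \eqref{n1} and the two claims of Step~2 over the blocks, we get
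\begin{equation}\label{sum}
\sum_{l\in J}\nu_{\zeta,l}\geq\nu_\zeta(\Omega_J)-d\geq-d .
\end{equation}
Thus, for each $y$, the order of $\bigwedge_Jm_l^*$ at $\zeta$ is at least $-d$. Its pairing with $\bigwedge_Jm_l$ is $1$, so $\bigwedge_Jm_l$ vanishes to order at most $d$.

If the values at $\zeta$ of a holomorphic family of vectors satisfy $d'$ independent relations, then their exterior product vanishes to order at least $d'$. Hence the $d$ relations coming from the degenerate couples generate all relations between the $m_l(y;\zeta)$, $l\in J$. To a degenerate couple $l<l'$ we associate the pair $(\zeta+l,l'-l)$, whose speed is $c$. As $N$ is arbitrary, this proves (ii). A point is an endpoint of at most one pair of speed $c$, so the endpoints are distinct.

The vectors $m_l(y;\zeta)$, $l\in J\setminus\{0\}$, satisfy $d$ independent relations if $\zeta\notin Z$, and at least $d-1$ in any case. The first inequality of \eqref{contr}, written for $m$ and $m^*$, shows that $m^*$ is regular at $\zeta$ if $\zeta\notin Z$, and has at most a simple pole otherwise.

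If $\zeta\in Z$, then $m_0(\zeta)$ is proportional to some $m_l(\zeta)$ with $l\neq0$. Since $(m_0,m^*)=1$ and $(m_l,m^*)=0$, the function $m^*$ must have a pole at $\zeta$. But $\nu_\zeta(m^*)\geq-\nu_\zeta(D(k)D(k-1))$. So $\zeta$ is a zero of $D(k)D(k-1)$, and $B$ converges by \eqref{trace}. Now $Bm^*$ has no pole, and (i) follows from \eqref{star} and (a).

Finally, under the assumption of (iii) all blocks are single indices and $d=0$. We have $\sum_J\nu_{\zeta,l}\leq\nu_\zeta(\omega_J^\infty)\leq0$. In view of \eqref{sum}, each of the inequalities \eqref{n1} that we added is an equality. For $l=0$ this expresses $\nu_\zeta(\delta)$ in terms of $u(0)$ and of the order $\prec$. That order depends only on the integer part of $c/6-2\re\zeta$. This completes the proof of Proposition~\ref{key}.
\end{proof}

\section{Identification of the limit profiles}
We keep the notation of Section~4, and we set $B_-=\prod_jb_{\zeta_j}$ and $B_+=\prod_jb_{\zeta_j+r_j}$.

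\begin{prop}\label{ident}
The function $V$ is given by \eqref{bs}, with the pairs and the numbers $\gamma_j$ of Proposition~\ref{key}. It is zero if there is no pair. Moreover $m\to B_\pm$ in $L^2(\T)$ as $y\to\pm\infty$, locally uniformly in $k$.
\end{prop}

\begin{proof}
We use a transformation operator of Gelfand-Levitan-Marchenko type. Fix $y$. For almost every real $k$ we have $\|m\|\leq1$, $\|m^*\|\leq1$ and $(m,m^*)=1$. So $m^*=\overline m$, and by \eqref{wedge} the $m_l(k)$ are orthonormal.

On $\C_+$ we have $\|m-1\|^2\leq2\re(1-\av m)$. The right hand side is a nonnegative harmonic function which is $O(1/\beta)$ on the imaginary axis, by \eqref{large}. It is thus the Poisson integral of a finite measure, and $m-1$ belongs to the Hardy space $H^2$. The bounded function $B(m^*-1)$ has boundary values $B\,\overline{(m-1)}$, so it belongs to $H^2$ as well. This means that $m-1$ is orthogonal to $BH^2$.

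Let $\mathcal E_x$ be the closed span in $L^2(x,\infty)$ of the functions $e^{i\zeta x'}$, $\zeta\in Z$. By the Paley-Wiener theorem, for almost every $x$,
\begin{equation}\label{kern}
e^{ikx}m(x,k)=e^{ikx}+\int_x^\infty e^{ikx'}\,\overline{g_x(x')}\,dx',\qquad g_x\in\mathcal E_x .
\end{equation}
The norm of $g_x$ is periodic in $x$ and square integrable over a period. If $Z$ is empty, then $m=1$, and \eqref{jost} gives $V=0$.

In general, define $Th(x)=h(x)+\int_x^\infty h\,\overline{g_x}\,dx'$. This operator commutes with translation by $2\pi$. In the Bloch decomposition of $L^2(\R)$, it acts on the fiber $k\in[0,1)$ by $e^{ilx}\mapsto m_l(k)$. For almost every $k$ this map is an isometry. It differs from the identity by a Hilbert-Schmidt operator, because $m-1\in H^2$. Hence it has index zero and is unitary. So $T$ is unitary on $L^2(\R)$. Written for the kernels, the identity $TT^*=1$ says that $Tg_x=0$ on $(x,\infty)$, for almost every $x$. In other words, $g_x$ belongs to the closed space
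$$
\mathcal K_x=\{h\in\mathcal E_x\,:\,Th=0\text{ on }(x,\infty)\}.
$$

\begin{lemma}\label{synth}
The space $\mathcal K_x$ is the closed span of the functions $f_j(\cdot,y)$.
\end{lemma}

\begin{proof}
By \eqref{kern}, a finite sum $\sum c_\zeta e^{i\zeta x'}$ belongs to $\mathcal K_x$ if and only if $\sum c_\zeta e^{i\zeta x'}m(x',\zeta)=0$ for $x'>x$. This condition splits according to the classes of $\zeta$ modulo $\Z$. By Proposition~\ref{key}(ii), it holds exactly for the linear combinations of the $f_j$.

It remains to see that finite sums are dense in $\mathcal K_x$. The contraction $\mathcal Sh=h(\cdot+2\pi)$ of $L^2(x,\infty)$ preserves $\mathcal K_x$. Let $z_1,z_2,\dots$ be the distinct values of $e^{2\pi i\zeta}$, $\zeta\in Z$. Since $\sum_Z\im\zeta<\infty$, each value is taken finitely often, and $\sum(1-|z_s|)<\infty$. Let $\mathfrak b_N$ be the Blaschke product of the disc with zeros $z_s$, $s>N$, normalized to be positive at $0$.

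The operator $\mathfrak b_N(\mathcal S)$ is a contraction and a strong limit of polynomials in $\mathcal S$ (see \cite{SF}). It therefore preserves $\mathcal K_x$. It multiplies $e^{i\zeta x'}$ by $\mathfrak b_N(e^{2\pi i\zeta})$. Hence it maps $\mathcal E_x$ into the span of finitely many exponentials, and it tends strongly to the identity on $\mathcal E_x$ as $N\to\infty$.
\end{proof}

We resume the proof of Proposition~\ref{ident}. The relation $Tf_j=0$ reads
$$
f_j(x)=-\int_x^\infty f_j\,\overline{g_x}\,dx'.
$$
Thus $-g_x$ represents on $\mathcal K_x$ the evaluation at $x$. Let $g_x^N$ be the orthogonal projection of $g_x$ on the span of $f_1,\dots,f_N$. Differentiating the Gram determinant and using Lemma~\ref{synth}, we get
\begin{equation}\label{kappa}
-\p_x\log\tau_N=\|g_x^N\|^2_{L^2(x,\infty)}\ \nearrow\ \|g_x\|^2_{L^2(x,\infty)}=:\varkappa(x,y).
\end{equation}

Consider on $\mathcal E_x$ the functionals $h\mapsto\beta\int_x^\infty e^{-\beta(x'-x)}h\,dx'$. Their squared norms are
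$$
\frac\beta2\big(1-|B(i\beta)|^2\big)\leq2\sum_Z\im\zeta ,
$$
and on each exponential they converge to the evaluation at $x$ as $\beta\to\infty$. It follows that $\varkappa$ is bounded. Applying these functionals to $g_x$, we find that $\beta(m(x,i\beta)-1)\to-\varkappa$, boundedly and almost everywhere. Now let $\beta\to\infty$ in the equation
$$
im_y+m_{xx}-2\beta m_x+Vm=0,\qquad k=i\beta .
$$
We obtain $V=-2\varkappa_x$. By \eqref{kappa}, this is \eqref{bs}.

Finally, let $m^N$ be defined by \eqref{kern} with $g_x^N$ in place of $g_x$. Since $\tau_N(x+2\pi)=\tau_N(x)\exp(-4\pi\sum_{j\leq N}\im\zeta_j)$, the mean of the left hand side of \eqref{kappa} is $2\sum_{j\leq N}\im\zeta_j$. Hence, uniformly in $y$,
$$
\|m-m^N\|^2\leq\beta^{-1}\sum_{j>N}\im\zeta_j .
$$
As $y\to+\infty$, suitable multiples of the $f_j$ converge to the distinct exponentials $e^{i(\zeta_j+r_j)x}$. So $m^N$ converges to a rational function of $k$ which equals $1$ at infinity, has at most simple poles at the points $\bar\zeta_j+r_j$, and vanishes at the points $\zeta_j+r_j$, $j\leq N$. This function is $\prod_{j\leq N}b_{\zeta_j+r_j}$. The case $y\to-\infty$ is the same, with $\zeta_j$ in place of $\zeta_j+r_j$.
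\end{proof}

\section{End of the proof of Theorem~\ref{thm1}}
The sequence $u(t_n)$ is bounded in the Hilbert space $E$, which embeds compactly in $L^2_{loc}$. We extract weak limits of translates in $y$ successively, as in \cite{Ge}. Along a subsequence, this gives at most countably many nonzero $V_j\in E$ and mutually diverging sequences $y_n^j$ such that $u(t_n,x,y+y_n^j)\rightharpoonup V_j$. The remainders
$$
R_n^N=u(t_n)-\sum_{j\leq N}V_j(x,y-y_n^j)
$$
satisfy $\limsup_n\|R_n^N\|_E\leq C$ and
$$
\lim_{N}\limsup_{n}\sup_{y}\|R_n^N\|_{L^2(\T\times[y,y+1])}=0 .
$$
The embedding $H^{1/2}\subset L^4$ on unit strips gives $\|R\|_{L^3}^3\lesssim\|R\|_E^2\sup_y\|R\|_{L^2(\T\times[y,y+1])}$. Interpolating with $L^2$ and $L^6$, we obtain \eqref{res}.

After a diagonal extraction, $y_n^j/t_n\to c_j$ and Sections 4 and 5 apply to each $j$. Since $V_j\neq0$, the speed $c_j$ is finite and $V_j$ is a bound state. Denote by $\delta_j$ and $B_{j,\pm}$ the associated functions, and by $\Sigma$ the list of the pairs of all the $V_j$. It remains to compare $\Sigma$ with the zeros of $D$, and to show that it depends only on $u_0$.

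\subsection{Counting the zeros}
Let $\zeta\in\C_+$. Let $\Gamma$ be a circle around $\zeta$ whose closed disc lies in $\C_+$ and contains no zero of $D(k)D(k-1)$ other than $\zeta$. For $k\in\Gamma$, the identity $(\mu,\mu^*)=1$, Proposition~\ref{direct} and \eqref{G1} give
\begin{equation}\label{quiet}
|\av\mu\av{\mu^*}-1|=|(\mu-\av\mu,\mu^*)|\leq C_\Gamma\int e^{-2\beta|y-y'|}\|u(t,y')\|\,dy' .
\end{equation}
Where the right hand side is less than $1$ on $\Gamma$, the winding number $W(t,y)$ of $k\mapsto\av\mu$ along $\Gamma$ is well defined and locally constant in $y$. By Proposition~\ref{direct}, it equals $0$ near $y=+\infty$, and it equals $\nu_\zeta(D)-\nu_{\zeta-1}(D)$ near $y=-\infty$.

Take $N$ large, then $L$ large, then $n$ large. By \eqref{res}, at time $t_n$ the right hand side of \eqref{quiet} is less than $1$ outside the intervals $|y-y_n^j|<L$, $j\leq N$. By Proposition~\ref{ident},
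$$
W(t_n,y_n^j\pm L)=\nu_\zeta(\delta_jB_{j,\pm}).
$$
So $W$ increases by $\nu_\zeta(B_{j,-}/B_{j,+})$ when $y$ decreases across the $j$-th interval. This number is $1$ if $V_j$ has a pair with lower endpoint $\zeta$, it is $-1$ if $V_j$ has a pair with upper endpoint $\zeta$, and it is $0$ otherwise. We conclude that, for every large $N$,
$$
\nu_\zeta(D)-\nu_{\zeta-1}(D)=\sum_{j\leq N}\nu_\zeta(B_{j,-}/B_{j,+}).
$$
In particular only finitely many pairs of $\Sigma$ have the endpoint $\zeta$. Add these identities for $\zeta,\zeta-1,\zeta-2,\dots$; only finitely many are nontrivial. We find that $\nu_\zeta(D)$ is the number of pairs $(\zeta',r)$ of $\Sigma$ with $\zeta\in\{\zeta',\dots,\zeta'+r-1\}$. This is the partition property.

\subsection{Dependence on the initial datum only}
Let $(\zeta,r)$ be any pair, and let $c$ be its speed. Choose $\ep\in(0,6)$ such that $c\pm\ep$ is none of the $c_j$. No other pair with an endpoint at $\zeta$ has its speed in $[c-\ep,c+\ep]$. By the previous subsection, for large $n$ the number of occurrences of $(\zeta,r)$ in $\Sigma$ is
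$$
W(t_n,(c-\ep)t_n)-W(t_n,(c+\ep)t_n).
$$
Along $y_n=(c\pm\ep)t_n$ the weak limit $V$ is zero. So $\mu^\infty$, a bounded solution of the free equation, does not depend on $(x,y)$. The two winding numbers are therefore the orders $\nu_\zeta(\delta)$ for these two sequences. By Proposition~\ref{key}(iii), they depend only on $u_0$, $\zeta$ and $r$. The proof of Theorem~\ref{thm1} is complete. \qed

\section{Waves with distinct speeds and perturbations of a Zaitsev wave}
\begin{proof}[Proof of Theorem~\ref{thm2}]
Write $Q_j=Q_{\zeta_j,r_j}$. Let $(x_j(t),y_j(t))$ be a point $(x',y')$ at which
$$
\int e^{-|y|}\|u(t,\cdot+x',y+y')-Q_j(\cdot,y)\|^2\,dy+|y'/t-c_j|
$$
is within $1/t$ of its infimum. Given $t_n\to+\infty$, extract a subsequence as in Theorem~\ref{thm1}. Since the speeds are distinct, each bound state has a single pair. After relabeling, $V_j$ is a translate of $Q_j$, and so the infimum tends to zero.

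It follows that $y_j(t_n)/t_n\to c_j$, and that $u(t_n)$ does not tend to zero near $y_j(t_n)$. Only one profile has speed $c_j$, so $y_j(t_n)-y_n^j$ is bounded. Comparing the two local limits, we get
$$
Q_j(x-x_j(t_n),y-y_j(t_n))-V_j(x,y-y_n^j)\to0\quad\text{in }L^p .
$$
The profiles separate, so $\sum\|Q_j\|_{L^p}^p<\infty$. By \eqref{res}, for fixed $N$ the $p$-th power of the norm in Theorem~\ref{thm2} tends to $\sum_{j>N}\|Q_j\|^p_{L^p}$ along our subsequence. As $t_n$ was arbitrary, this limit holds as $t\to+\infty$, and $y_j(t)/t\to c_j$.
\end{proof}

We close with a form of asymptotic stability. Since there are arbitrarily small solitary waves, it has to allow for them.

\begin{prop}
Let $\zeta\in\C_+$ and $\ep>0$. If $u_0$ is close enough to $Q_{\zeta,1}$ in $E$, then $\Sigma$ consists of one pair $(\zeta',1)$ with $|\zeta'-\zeta|<\ep$, and possibly of other pairs $(\zeta_j,r_j)$ with $\sum r_j\im\zeta_j<\ep$.
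\end{prop}

\begin{proof}
We may assume $2\ep<\im\zeta$. For a single pair, the function $m^1$ of Section~5 is the binary Darboux transform of the free Jost function (see \cite{MS}). It is a bounded solution of \eqref{jost} with the potential $2\p_x^2\log\tau_1$, and it tends to $B_\pm$ as $y\to\pm\infty$. For $u_0=Q_{\zeta,1}$ we thus have $a=b_\zeta/b_{\zeta+1}$ and $D=b_\zeta$.

Next, a Fourier expansion of \eqref{Q} gives
$$
\av{Q_{\zeta,1}^2}=\frac{2s^2\cosh Y}{(\cosh^2Y-s^2)^{3/2}},\qquad Y=2y\im\zeta,\quad s^2=\frac{4(\im\zeta)^2}{1+4(\im\zeta)^2}.
$$
Integrating in $y$, we get $\|Q_{\zeta,1}\|_{L^2}^2=8\im\zeta$. So \eqref{trace} is an equality for $Q_{\zeta,1}$.

By Montel's theorem and the uniqueness in Proposition~\ref{direct}, $D$ depends continuously on $u_0\in E$. By Hurwitz's theorem, for $u_0$ near $Q_{\zeta,1}$ it has a simple zero $\zeta'$ near $\zeta$. By \eqref{trace}, the imaginary parts of its other zeros add up to less than $\ep$. The partition property in Theorem~\ref{thm1} gives the result.
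\end{proof}

\end{document}
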